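\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small,sc]{caption}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bit}[1]{\langle{#1}\rangle}
\newcommand{\conc}{\mathbin{\|}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title{Highly Independent Hashing at Siegel's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
This paper is about two tasks in the word RAM model:
\begin{itemize}
\item Evaluating a $k$-independent hash function on a universe of size $u$ as fast as a given amount of space allows.
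\item Listing the neighbors of a vertex in a compactly stored, unbalanced lossless expander.
\end{itemize}
Siegel proved that a $k$-independent function evaluated with $t<k$ probes needs space about $k(u/k)^{1/t}$.
Christiani, Pagh and Thorup (STOC 2015) came within a factor $\log t$ of this time bound when $k=u^{O(1/t)}$, with a wider gap for larger $k$, and asked whether the gap can be closed.
We close it. For all $t\le k\le u$ we give a randomized construction of $k$-independent hash functions with space $O(k(u/k)^{1/t})$ and evaluation time $O(t)$.
At one end of the tradeoff this is space $O(k)$ and time $O(\log(u/k))$.
In the same space we represent lossless expanders of degree $O(t)$ whose neighbor lists are computed in time $O(t)$.
\end{abstract}

\section{Introduction}

\emph{`Short cuts make long delays.'} --- Peregrin Took.

\medskip

A random hash function is $k$-independent if its values on any $k$ distinct keys are independent and uniform.
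A polynomial with $k$ random coefficients has this property, but evaluating it means reading all of the coefficients.
Siegel~\cite{siegel} showed that one can read far less at the price of more space, and he determined the price in the cell probe model.
For keys from a universe of size $u$, and with cells and hash values of $\Theta(\log u)$ bits, a representation in $s\ge 2k$ cells needs
\begin{equation}\label{eq:siegel}
\Omega\left(\min\left\{k,\ \frac{\log(u/k)}{\log(s/k)}\right\}\right)
\end{equation}
probes per evaluation.
Polynomials meet the first term.
The second is met in the cell probe model~\cite{siegel,larsen}, where the algorithm may consult a fixed expander graph free of charge.
On a real machine the graph must be stored and its edges computed, and in every previous construction this has cost more than \eqref{eq:siegel} allows.
We show that the second term can be met on the word RAM.

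\paragraph{Hash functions and expander graphs}
Suppose that each key is assigned $d$ table cells, and that every set of at most $k$ keys contains a key with a cell of its own.
Then the sum of the random contents of a key's cells is a $k$-independent function~\cite{siegel}.
Conversely, a $k$-independent assignment of cells is likely to be an expander.
Christiani, Pagh and Thorup~\cite{cpt} alternate between these two implications to move from small universes to large ones.
We work within their framework.

\paragraph{Method}
The fastest recursion in~\cite{cpt} calls itself on both halves of the key, which is the source of its factor $\log t$.
Ours calls itself once.
We first give each key $O(t)$ cells by a rule that is \emph{not} an expander, but that fails on few sets of keys.
From the contents of these cells we compute a fingerprint, in which the number of key bits beyond $\log k$ has been halved.
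We prove that every set of at most $k$ keys contains either a key with many cells of its own, or a key with a fingerprint of its own.
It then suffices to hash the fingerprints recursively, and the costs form a geometric series.

\subsection{Our contribution}

Our main result, Theorem~\ref{thm:main}, gives $k$-independent hashing in space $O(s)$ and time $O(t)$, where
\[
s=k(u/k)^{1/t},\qquad 1\le t\le k\le u .
\]
These are all the parameters for which the second term of \eqref{eq:siegel} is the relevant one.
Table~\ref{tab:results} shows the earlier bounds.
For $k=u^{O(1/t)}$ the time drops from $O(t\log t)$ to $O(t)$.
The gain grows with $k$: for $k=\sqrt u$ and space close to $k$, the time drops from $O(\log^2u)$ to $O(\log u)$, and the space from $O(k\log^2u)$ to $O(k)$.
Corollary~\ref{cor:expander} is the corresponding result for expanders.

\begin{table}[t]
\centering
\renewcommand\arraystretch{1.35}
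\caption{Space and time for $k$-independent hashing}
\label{tab:results}
\small
\begin{tabular}{|c|c|c|}\hline
{\bf Reference} & {\bf Space} & {\bf Time}\\ \hline\hline
Polynomials~\cite{wegman} & $k$ & $O(k)$\\ \hline
Double tabulation~\cite{thorup} & $k^{5t}+u^{1/t}$ & $O(t)$\\ \hline
\cite[Corollary 1]{cpt} & $ku^{1/t}t^3$ & $O(t^2+t^3\log k/\log u)$\\ \hline
\cite[Corollary 2]{cpt} & $k^2u^{1/t}t^2$ & $O(t\log t+t^2\log k/\log u)$\\ \hline
\cite[Corollary 3]{cpt}, for $k=u^{O(1/t)}$ & $ku^{1/t}t$ & $O(t\log t)$\\ \hline
\cite[Corollary 4]{cpt}, with $t=\log u$ & $k\log u\log k$ & $O(\log u\log k\log(\log u/\log k))$\\ \hline
Theorem~\ref{thm:main} & $k(u/k)^{1/t}$ & $O(t)$\\ \hline
Theorem~\ref{thm:main}, with $t=\log(u/k)$ & $k$ & $O(\log(u/k))$\\ \hline\hline
Cell probe lower bound~\cite{siegel} & $k(u/k)^{1/t}$ & $t<k$ probes\\ \hline
Cell probe upper bound~\cite{larsen} & $k(u/k)^{1/t}$ & $O(t)$ probes\\ \hline
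\end{tabular}

\medskip
\begin{minipage}{0.85\textwidth}\footnotesize
Table notes: Space is in words of $\Theta(\log u)$ bits, up to constant factors.
Theorem~\ref{thm:main} assumes $t\le k$ and a range whose size is a power of two.
\end{minipage}
\end{table}

As in~\cite{siegel,thorup,cpt}, the family of functions is built by a randomized procedure that can fail, here with probability at most $1/s$.
When it succeeds, the family is exactly $k$-independent on all sets of keys at once.
If the size of the range is not a power of two, we get the same time but an extra factor $t$ in space (Corollary~\ref{cor:range}).
That factor can be removed whenever $s\ge kt^2$.
Our constants are large, and we have not tried to reduce them.

\paragraph{Applications}
The construction can replace those of~\cite{siegel,thorup,cpt} wherever they serve as a black box, as they do in the real-time dictionaries of~\cite{cpt} and the recent multiset sketches of~\cite{klausen}.
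For example, space $O(ku^{\varepsilon})$ now goes with time $O(1/\varepsilon)$, for every $k\ge1/\varepsilon$.

\section{Background and overview}

\paragraph{Expander hashing}
Siegel~\cite{siegel} obtained a large expander as a power of a small random one, which makes the degree exponential in $t$.
Thorup~\cite{thorup} showed that simple tabulation gives an expander of degree $O(t)$, but with tables of size $k^{\Theta(t)}$.

Christiani et al.~\cite{cpt} have two recursions.
The first adds one character to the key at a time and makes $O(t)$ lookups for each of the $t$ characters.
The second concatenates the neighbors of the two halves of the key, so its time satisfies $T(t)=2T(t/2)+O(t)$.
Concatenation also squares the table size, unless one knows how the set of keys is shaped: it may have $N$ different first halves, each with $k/N$ second halves, for any $N$.
Their Lemma~4 tries all values of $N$ at a fine granularity, which costs a further factor of up to $t$.

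\paragraph{Cell probe and explicit constructions}
Larsen et al.~\cite{larsen} match \eqref{eq:siegel} in the cell probe model down to space $O(k)$, and point out that a word RAM implementation is missing.
Dodis, Lovett and Wichs~\cite{dodis} show that there exist $k$-independent families of $O(k\log u)$ bits that read only $O(\log u)$ bits per evaluation.
To be made explicit, their families need optimal explicit lossless expanders.
They also study almost $k$-independent families, which we do not consider.
The explicit expanders of Guruswami, Umans and Vadhan~\cite{guv} have polylogarithmic degree and polynomially more right vertices than necessary, and so do not reach \eqref{eq:siegel}.

\paragraph{Halving the excess}
Call $\Delta=\log(u/k)$ the \emph{excess} of the universe.
Specifying one of the keys in a set of size $k$ takes about $\Delta$ bits.
We construct an assignment of cells, called a \emph{filter}, such that the sets on which it fails can be specified with about $\Delta/10$ bits per key.
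Filters are much easier to build than expanders.
For large universes an error-correcting code is one.
For universes close to $k$ we use the product from~\cite[Lemma 4]{cpt}, but need only a constant number of values of $N$.

Now let $z$ be a fully random function to $\log k+\Delta/2$ bits.
By a union bound, every set on which the filter fails would contain a key with a unique value of $z$.
Of course we have no such $z$. Instead we obtain $z$ by tabulation on the filter itself.
This looks circular, since $z$ then lacks independence on exactly the sets that matter.
However, a \emph{minimal} counterexample can be ordered so that nearly half of its keys receive a fresh random value of $z$ that must repeat an earlier one.
That is enough for the union bound (Lemma~\ref{lem:fingerprint}).

The overall shape, a linear-time step around one recursive call of half the size, is that of Spielman's codes~\cite{spielman}.
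Lemmas~\ref{lem:tab}--\ref{lem:short} adapt known techniques. The new argument is in Section~\ref{sec:halving}.

\section{Our constructions}

We first collect the basic tools and prove the halving step.
We then apply it to universes of size at most $k^{3/2}$, and finally to all universes.

\subsection{Model of computation}

We use the word RAM with word size $w=\Omega(\log u)$.
Evaluation uses only addition, subtraction, comparisons, shifts and bitwise operations, and every string it manipulates has $O(\log u)$ bits.
Space is counted in bits.
Tables are packed consecutively, with entry lengths rounded up to powers of two, so entries are located by shifts and additions.

A randomized \emph{setup} builds a family of functions.
A member of the family is then \emph{sampled} by drawing a uniformly random bit string.
Space bounds include both the output of the setup and one such string.
The setup may fail to produce a family with the desired property, but the time and space bounds hold regardless.
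Each table we store is either random or is filled in amortized constant time per entry, so the setup takes time linear in the number of bits stored.

\subsection{Notation and definitions}

Following~\cite{cpt}, we write $\bit a=\{0,1\}^a$ and use $\conc$ for concatenation.
Logarithms are binary. We pad keys with zeros and truncate outputs when needed.
The constructions have integer parameters $\ell,\kappa,n$, and we put
\[
u=2^\ell,\qquad k=2^\kappa,\qquad \Delta=\ell-\kappa,\qquad \tau=\lceil\Delta/n\rceil .
\]
Unless we say otherwise, the parameters are \emph{admissible}, meaning that
\[
\kappa\ge2,\qquad n_0\le n\le\Delta,\qquad \tau\le k .
\]
Here $n_0$ is a sufficiently large constant, chosen after all other constants.

A function or family is \emph{cheap} if it is evaluated in time $O(\tau)$ and stored in $k2^{O(n)}\ell$ bits.
Every $\mathbb F_2$-linear map between strings of $O(\ell)$ bits is cheap.
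To see this, cut the input into $O(\tau)$ pieces of $\lceil\ell/\tau\rceil\le\kappa/\tau+n+1$ bits and tabulate the map on each piece.
There are $O(\tau k^{1/\tau}2^n)$ entries, and $\tau k^{1/\tau}=O(k)$ for $1\le\tau\le k$.

\begin{definition}
Let $E:\bit\ell\to\bit a^d$.
The \emph{cells} of a key $x$ are the $d$ pairs $(j,E(x)_j)$, and $E(B)$ is the set of all cells of the keys in $B$.
Put $c_E(x,B)=|E(\{x\})\cap E(B)|$.
A key $x\in S$ is \emph{exposed} in $S$ if $c_E(x,S\setminus\{x\})<d/2$.
For a list $\cE$ of such functions, $x$ is exposed if it is exposed for at least one member of the list.
A nonempty set with no exposed key is \emph{covered}.
The function $E$ is \emph{$k$-majority-unique} if no set of at most $k$ keys is covered.
\end{definition}

Write $\loss(S)=d|S|-|E(S)|$.
A cell shared by $i\ge2$ keys contributes $i-1\ge i/2$ to the loss, so
\begin{equation}\label{eq:loss}
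S\text{ is covered}\quad\Longrightarrow\quad\loss(S)\ge d|S|/4 .
\end{equation}

\begin{definition}
A random function $g:\bit\ell\to\bit b$ is \emph{adapted} to $\cE$ if, whenever $|S|\le k$ and $x$ is exposed in $S$, the value $g(x)$ is uniform and independent of the restriction of $g$ to $S\setminus\{x\}$.
\end{definition}

A function adapted to a $k$-majority-unique function is $k$-independent, as one sees by removing exposed keys one at a time.

\subsection{From uniqueness to independence}

Ordinary tabulation stores a full hash value in each cell, which costs a factor $d$ in space.
An exposed key has many cells of its own, so short entries suffice if we combine them with a resilient linear map in the sense of Chor et al.~\cite{chor}.
Dodis et al.~\cite{dodis} obtain a saving of the same kind from lossless expanders.

\begin{lemma}\label{lem:tab}
Let $E:\bit\ell\to\bit a^d$ with $d=O(\tau)$, let $b=O(\ell)$, and put $b_0=\lceil2(d+b+\ell)/d\rceil=O(\ell/d)$.
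With probability at least $1-2^{-\ell}$, a random linear map $G:\bit{b_0}^d\to\bit b$ has the following property.
If $T_1,\dots,T_d:\bit a\to\bit{b_0}$ are mutually independent $k$-independent functions, then
\[
g(x)=G\bigl(T_1(E(x)_1),\dots,T_d(E(x)_d)\bigr)
\]
is adapted to $E$.
\end{lemma}
\begin{proof}
The restriction of $G$ to a set $J$ of input characters fails to be onto only if some nonzero linear functional vanishes on its image.
This has probability at most $2^{b-|J|b_0}$.
So, except with probability $2^{d+b-db_0/2}\le2^{-\ell}$, the restriction is onto for every $J$ with $|J|\ge d/2$.

Let $|S|\le k$. The table values in the cells $E(S)$ are independent and uniform.
If $x$ is exposed in $S$, condition on the values in $E(S\setminus\{x\})$.
More than $d/2$ of the characters passed to $G$ for $x$ are still uniform, so $g(x)$ is uniform.
\end{proof}

When $a=\kappa+O(n)$, we store the $T_j$ as fully random tables, in $d2^ab_0=k2^{O(n)}\ell$ bits.
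Then $g$ is cheap apart from the cost of $E$.
For a list of $O(1)$ functions, the exclusive-or of independent functions adapted to the members is adapted to the list.

\subsection{From independence to expansion}

The $d$ cells of a key may take far more than $O(\ell)$ bits to write down, so we generate them by expander walks~\cite{aks}.
We also let the expander handle sets twice as large as the independence we start from.
This will keep the total space linear.

We use the following estimate twice. If $k\le u/3$, then
\begin{equation}\label{eq:sum}
\sum_{m=1}^k\binom um\Bigl(\frac mu\Bigr)^{4m}\le\sum_{m=1}^k\Bigl(\frac mu\Bigr)^{2m}\le\frac k{u^2}\le\frac1u ,
\end{equation}
since $\binom um\le(eu/m)^m$ and $(m/u)^m$ is decreasing for $1\le m\le u/e$.

\begin{lemma}\label{lem:walk}
Fix a constant $\varepsilon\in(0,1)$.
There are a constant $c$ and a cheap map $W:\bit{c\ell}\to\bit a^d$, with $a\le\kappa+n+1$ and $d=O(\tau)$, for which the following holds.
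If $F:\bit\ell\to\bit{c\ell}$ is $k/2$-independent, then with probability at least $1-2^{-\ell}$ the function $\Gamma=W\circ F$ satisfies
\[
|\Gamma(S)|\ge(1-\varepsilon)d|S|\qquad\text{for all $S$ with }|S|\le k .
\]
\end{lemma}
\begin{proof}
Let $a\in\{\kappa+n,\kappa+n+1\}$ be even.
The Margulis--Gabber--Galil graph on $\mathbb Z_{2^{a/2}}^2$ is $8$-regular, and its nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$ (see~\cite[Theorem 8.2]{hlw}).
Its $6n$-th power has degree $2^{18n}$ and eigenvalue bound $\lambda\le2^{-n}$.
We tabulate the neighbor function of this power.

Put $\delta=\varepsilon/3$, $q=\lceil8/\delta\rceil$ and $d=q\tau$.
The map $W$ reads its input as the start vertices and steps of $q$ walks of $\tau$ vertices each, and outputs these vertices.
It reads $q(a+18n(\tau-1))\le20q\ell$ bits, and it is cheap.

Let $Z_j$, $j\in J$, be vertex sets of density at most $\mu$, with $J$ nonempty.
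A random walk lies in $Z_j$ at every time $j\in J$ with probability at most $\mu(\mu+\lambda)^{|J|-1}$.
Indeed, every positive power of the transition matrix has norm at most $\mu+\lambda$ when its rows and columns are restricted to two such sets.

Fix $S=\{x_1,\dots,x_m\}$ with $m\le k/2$.
Its $qm$ walks are independent.
The loss of $S$ is the number of \emph{repeats}, that is, pairs $(i,j)$ with $\Gamma(x_i)_j=\Gamma(x_{i'})_j$ for some $i'<i$.
Fix a pattern of more than $\delta dm$ pairs. It meets more than $\delta qm$ of the walks.
Reveal the walks key by key and apply the bound above with $\mu=(m/k)2^{-n}$.
A walk that contains $h\ge1$ pairs of the pattern has repeats at all of them with conditional probability at most $(m/k)2^{-(n-1)h}$.
There are at most $2^{dm}$ patterns. For $n\ge2+2/\delta$ we get
\[
\Pr[\loss(S)>\delta dm]\le2^{dm}\Bigl(\frac mk\Bigr)^{\delta qm}2^{-(n-1)\delta dm}
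\le\Bigl(\frac mk\Bigr)^{8m}2^{-n\delta dm/2}\le\Bigl(\frac mu\Bigr)^{4m},
\]
where the last step uses $n\delta d\ge8\Delta$.
By \eqref{eq:sum}, with probability at least $1-2^{-\ell}$ every set of $m\le k/2$ keys has loss at most $\delta dm$.

Assume this, and let $k/2<|S|=m\le k$.
For each cell, fix a spanning tree on the keys of $S$ that have this cell.
The trees have $\loss(S)$ edges in total.
Choose a random subset $S'\subseteq S$ of size $k'=k/2\ge2$.
Each edge has both ends in $S'$ with probability $\frac{k'(k'-1)}{m(m-1)}\ge\frac{k'}{3m}$, and $\loss(S')$ is at least the number of such edges.
Hence $\loss(S)\,k'/(3m)\le\delta dk'$, that is, $\loss(S)\le\varepsilon dm$.
\end{proof}

By \eqref{eq:loss}, the choice $\varepsilon=1/5$ makes $\Gamma$ $k$-majority-unique.
We write $c_0$ for the corresponding constant $c$.

\subsection{A recursion with constantly many steps}

The next lemma is the simple recursion of~\cite[Theorem 1]{cpt}, started from a long first character.
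Its parameters need not be admissible.

\begin{lemma}\label{lem:short}
Let $c\ge1$ be an integer constant, $\sigma\ge8$ and $\ell\le\kappa+c\sigma$.
With failure probability at most $c2^{-\ell}$ one can construct a $k$-majority-unique function $\Gamma:\bit\ell\to\bit{\kappa+\sigma}^{32c}$.
It is evaluated by $O(1)$ operations and $O(1)$ calls to independently sampled $k$-independent functions from $\kappa+2\sigma$ bits to $O(\kappa+\sigma)$ bits.
\end{lemma}
\begin{proof}
We may pad the keys so that $\ell=\kappa+c\sigma$. Put $d=32c$.
Consider any $k$-independent function from at most $\ell$ bits to $\bit{\kappa+\sigma}^d$.
By \eqref{eq:loss} and a union bound over patterns of repeats, a given set of $m\le k$ keys is covered with probability at most
\[
2^{dm}\Bigl(\frac m{2^{\kappa+\sigma}}\Bigr)^{dm/4}\le\Bigl(\frac m{2^{\kappa+\sigma}}\Bigr)^{4cm}\le\Bigl(\frac mu\Bigr)^{4m}.
\]
By \eqref{eq:sum}, the function is $k$-majority-unique except with probability $2^{-\ell}$.

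Let $\Gamma_1$ be such a function on $\kappa+\sigma$ bits.
For $x\in\bit{\kappa+i\sigma}$ and $y\in\bit\sigma$ define
\[
\Gamma_{i+1}(x\conc y)=\bigoplus_{j=1}^dT_{i,j}\bigl(\Gamma_i(x)_j\conc y\bigr),
\]
where the $T_{i,j}$ are independently sampled $k$-independent functions with values in $\bit{\kappa+\sigma}^d$.
Suppose that $\Gamma_i$ is $k$-majority-unique.
In any nonempty set of at most $k$ keys $x\conc y$, some prefix $x$ has a cell $(j,\Gamma_i(x)_j)$ that no other prefix has.
A key with this prefix then reads an entry of $T_{i,j}$ that no other key reads.
So $\Gamma_{i+1}$ is $k$-independent, and the first paragraph applies to it.
Take $\Gamma=\Gamma_c$.
\end{proof}

\subsection{Halving the excess}\label{sec:halving}

Fix $\gamma=2^{-8}$.

\begin{definition}
A list of $q$ functions $E:\bit\ell\to\bit a^d$ is a \emph{$\Lambda$-filter} if the following hold.
\begin{itemize}
\item[--] For each $E$ in the list, two distinct keys share at most $\gamma^2d/q$ cells.
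\item[--] For each set $B$ of at most $k$ keys, the set
\[
\cl(B)=\{x: c_E(x,B)\ge\gamma d\text{ for every $E$ in the list}\}
\]
has at most $\Lambda$ elements.
\end{itemize}
\end{definition}

The second condition is a form of list recoverability.
Since $B\subseteq\cl(B)$, we always have $\Lambda\ge k$.
By the first condition, a covered set has more than $1/(2\gamma^2)=2^{15}$ keys.

\begin{lemma}\label{lem:count}
For $m\le k$, a $\Lambda$-filter has at most $\bigl(4(u/m)^{1/32}\Lambda/m\bigr)^m$ covered sets of size $m$.
\end{lemma}
\begin{proof}
Let $S$ be covered, with $|S|=m$.
Put each key of $S$ in a set $B_0$ independently with probability $p=4\gamma$.
Fix $x\in S$ and a function $E$ in the list.
Between $d/2$ and $d$ cells of $x$ belong to other keys of $S$. Assign each of these cells to one such key.
No key is assigned more than $\gamma^2d/q$ cells.
The number of cells assigned to keys in $B_0$ therefore has mean at least $2\gamma d$ and variance at most $p\gamma^2d^2/q$.
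By Chebyshev's inequality, $c_E(x,B_0)<\gamma d$ with probability at most $p/q$.
Hence $x\notin\cl(B_0)$ with probability at most $p$.

The set $B=B_0\cup(S\setminus\cl(B_0))$ satisfies $S\subseteq\cl(B)$ and has expected size at most $2pm=m/32$.
So every covered set of size $m$ lies in $\cl(B)$ for some $B$ of size at most $m/32$.
There are at most $(32eu/m)^{m/32}$ choices of $B$, and then at most $(e\Lambda/m)^m$ choices of $S$.
Finally, $e(32e)^{1/32}<4$.
\end{proof}

\begin{definition}
A list $\cE$ is \emph{selective} if it contains a $\Lambda$-filter as a sublist and every set covered for $\cE$ has at least $m_0$ keys, for some $\Lambda$ and $m_0$ with
\[
\Lambda\le m_0\,2^{\Delta/16}\qquad\text{and}\qquad\Delta m_0\ge128\,\ell .
\]
\end{definition}

From now on let $\ell'=\kappa+\lfloor\Delta/2\rfloor$.
The following lemma is the main step of the paper.

\begin{lemma}\label{lem:fingerprint}
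Let $\cE$ be selective, and let $z:\bit\ell\to\bit{\ell'}$ be a random function adapted to $\cE$.
With probability at least $1-2^{-\ell}$, every covered set $S$ with $|S|\le k$ contains a key $x$ with $z(x)\notin z(S\setminus\{x\})$.
\end{lemma}
\begin{proof}
Consider pairs $(S,P)$, where $S$ is a covered set of at most $k$ keys and $P$ is a partition of $S$ into parts of size at least two.
Call the pair \emph{critical} if every nonempty proper subset $S'\subset S$ contains a key that is exposed in $S'$, or a key that is the only member of its part in $S'$.
Being critical depends on $\cE$ but not on $z$.

Suppose that the conclusion fails.
Take an inclusion-minimal set $S$ for which it fails, and partition $S$ by the value of $z$.
By minimality this is a critical pair.
It therefore suffices to bound the probability that there is a critical pair $(S,P)$ with $z$ constant on every part.

Fix a critical pair with $m$ keys and $c\le m/2$ parts.
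We order its keys from last to first, without looking at $z$.
Choose $x_m$ arbitrarily.
For $i=m-1,\dots,1$, choose $x_i$ among the remaining $i$ keys so that it is exposed among them, or is the only remaining member of its part.
In the order $x_1,\dots,x_m$, exactly $c$ keys come first in their part.
So there are at least $m-1-c$ indices $i$ such that $x_i$ is exposed in $\{x_1,\dots,x_i\}$ and has an earlier key in its part.
For each of them, $z(x_i)$ is uniform given $z(x_1),\dots,z(x_{i-1})$, and it must equal a prescribed earlier value.
Thus $z$ is constant on every part with probability at most $2^{-\ell'(m-1-c)}$.

A set of size $m$ has at most $\binom mcm^{m-c}$ partitions into $c$ parts.
Since $4\le m\le2^{\ell'}$, the total contribution of a covered set of size $m$ is at most
\[
\sum_{c\le m/2}\binom mc\,m\Bigl(\frac m{2^{\ell'}}\Bigr)^{m-1-c}
\le4^m\Bigl(\frac m{2^{\ell'}}\Bigr)^{m/4}\le\bigl(4\cdot2^{-(\Delta-1)/8}\bigr)^m .
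\]
A set covered for $\cE$ is also covered for the filter, so Lemma~\ref{lem:count} applies.
For $m\ge m_0$ we have $k/m\le\Lambda/m\le2^{\Delta/16}$, and hence $u/m\le2^{17\Delta/16}$.
All covered sets of size $m$ together contribute at most
\[
\bigl(16\cdot2^{17\Delta/512}\cdot2^{\Delta/16}\cdot2^{-(\Delta-1)/8}\bigr)^m
\le\bigl(2^{5-15\Delta/512}\bigr)^m\le2^{-\Delta m/64},
\]
because $\Delta\ge n_0$.
The sum over $m\ge m_0$ is at most $2^{1-\Delta m_0/64}\le2^{-\ell}$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\Delta\ge2n$ and $b=O(\ell)$. Suppose that we are given
\begin{itemize}
\item[--] a selective list $\cE$, and cheap families adapted to $\cE$ with output lengths $\ell'$ and $b$;
\item[--] a $k/2$-independent family $\cF'$ from $\bit{\ell'}$ to $\bit{c_0\ell'}$.
\end{itemize}
Then, with failure probability $O(2^{-\ell'})$, we can build a $k$-independent family from $\bit\ell$ to $\bit b$.
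It is cheap, apart from storing one function of $\cF'$ and evaluating that function once.
\end{lemma}
\begin{proof}
The triple $(\ell',\kappa,n)$ is admissible, and $\ell=O(\ell')$.
During the setup, sample a function from $\cF'$ and turn it into a $k$-majority-unique function on $\bit{\ell'}$ by Lemma~\ref{lem:walk}.
Lemma~\ref{lem:tab} then gives a $k$-independent family $\mathcal H$ from $\bit{\ell'}$ to $\bit b$.
Also during the setup, sample $z:\bit\ell\to\bit{\ell'}$ adapted to $\cE$, and assume that it satisfies Lemma~\ref{lem:fingerprint}.

To sample a member of the new family, independently draw $h\in\mathcal H$ and a function $g:\bit\ell\to\bit b$ adapted to $\cE$, and put
\begin{equation}\label{eq:recursion}
f(x)=g(x)\oplus h(z(x)).
\end{equation}
Let $1\le|S|\le k$.
If some $x$ is exposed in $S$, then $g(x)$ is uniform given $h$ and the other values of $g$ on $S$.
Otherwise $S$ is covered, so some $x\in S$ has a unique value of $z$.
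Then $h(z(x))$ is uniform given $g$ and the other values of $h\circ z$ on $S$.
In both cases $f(x)$ is uniform and independent of the restriction of $f$ to $S\setminus\{x\}$.
Induction on $|S|$ shows that $f$ is $k$-independent.
\end{proof}

\subsection{Universes close to $k$}

When $u\le k^{3/2}$, we can afford random tables indexed by half a key.
We combine two such tables by the product of~\cite[Lemma 4]{cpt}, and analyze it as in block-source extraction~\cite{nz}.
The division of the output bits between the halves only has to be right up to a small fraction of $\Delta$.
So a constant number of divisions is enough.

\begin{lemma}\label{lem:near}
Let $\Delta\le\kappa/2$.
With failure probability $O(2^{-\ell})$ we can build a selective list of $O(1)$ cheap functions, each with $O(\tau)$ output characters of at most $\kappa+2n$ bits.
\end{lemma}
\begin{proof}
Put $\sigma=\lceil\Delta/64\rceil$ and $h=\lceil\ell/2\rceil$, and view a key as a pair $(x_1,x_2)\in\bit h^2$.
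We have $2h-\kappa\le\Delta+1$, and $\kappa-h\ge\kappa/5$ since $\kappa\ge2n_0$.
Choose integers
\[
\kappa-h=a_1<a_2<\dots<a_q=h
\]
with gaps at most $\sigma$ and $q\le66$.
Let $\eta=\gamma^2/66$, $K=16/\gamma$ and $d=40\tau/\eta$.
For each value $a$ of the form $a_i$ or $\kappa-a_i$, store a fully random table $f_a:\bit h\to\bit{a+n}^d$.
These tables take $O(k^{3/4}\kappa^2)=O(k)$ bits. Define
\[
E_i(x_1,x_2)_j=f_{a_i}(x_1)_j\conc f_{\kappa-a_i}(x_2)_j\qquad(1\le i\le q,\ 1\le j\le d).
\]

\emph{The tables.}
We claim that each $f_a$ has the following properties, except with probability $2\cdot2^{-\ell}$.
\begin{enumerate}
\item[(i)] The outputs for two distinct inputs agree in at most $\eta d$ positions.
\item[(ii)] For all $Z_1,\dots,Z_d\subseteq\bit{a+n}$ of size at most $2^a$, fewer than $K2^a$ inputs $y$ have $f_a(y)_j\in Z_j$ for at least $\gamma d/2$ indices $j$.
\end{enumerate}
Property (i) fails with probability at most $2^{2h+d-\eta d\kappa/5}\le2^{2h-\eta d\kappa/10}\le2^{2h-4\kappa}\le2^{-\ell}$.

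For (ii), put $M=K2^a$.
There are at most $(e2^n)^{2^ad}\le2^{\gamma ndM/8}$ choices of the sets $Z_j$.
There are at most $(e2^h/M)^M\le2^{(\Delta+1)M}$ sets of $M$ inputs.
A given input has $\gamma d/2$ or more hits with probability at most $2^{d-\gamma nd/2}$, independently of the other inputs.
Both $d$ and $\Delta+1$ are at most $\gamma nd/8$.
So (ii) fails with probability at most $2^{-\gamma ndM/8}\le2^{-M}\le2^{-\ell}$.

\emph{The filter.}
By (i), two distinct keys share at most $\eta d\le\gamma^2d/q$ cells under each $E_i$.
Now fix $B$ with $|B|\le k$, and let $\deg(x_1)$ be the number of $x_2$ with $(x_1,x_2)\in\cl(B)$.
Fix $i$ and write $a=a_i$.
For $v\in\bit{a+n}$ let
\[
Z_j(v)=\{v':(j,v\conc v')\in E_i(B)\}.
\]
Call $v$ \emph{heavy at $j$} if $|Z_j(v)|>2^{\kappa-a}$.
At most $2^a$ values are heavy at any given $j$.
By (ii), there are fewer than $K2^a$ values $x_1$ such that $f_a(x_1)_j$ is heavy at $j$ for at least $\gamma d/2$ indices.

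Fix any other $x_1$.
If $(x_1,x_2)\in\cl(B)$, then $f_{\kappa-a}(x_2)_j\in Z_j(f_a(x_1)_j)$ for at least $\gamma d/2$ indices at which $f_a(x_1)_j$ is not heavy.
Apply (ii) to $f_{\kappa-a}$, using these sets at the non-heavy indices and empty sets elsewhere.
This gives $\deg(x_1)<K2^{\kappa-a}$. We have shown that, for every $i$,
\[
|\{x_1:\deg(x_1)\ge K2^{\kappa-a_i}\}|<K2^{a_i}.
\]
All degrees are at most $2^h<K2^{\kappa-a_1}$.
The values $x_1$ with degree in $[K2^{\kappa-a_{i+1}},K2^{\kappa-a_i})$ account for at most $K^2k2^\sigma$ keys of $\cl(B)$.
Those with degree below $K2^{\kappa-h}$ account for at most $Kk$ keys.
Hence $E_1,\dots,E_q$ is a $\Lambda$-filter with $\Lambda=qK^2k2^\sigma$.

\emph{Small sets.}
Put $m_0=k2^{-2\sigma}$.
Apply Lemma~\ref{lem:short} with $\kappa-2\sigma$ in place of $\kappa$ and with $c=66$.
The functions it calls have $\kappa$-bit inputs, so we store them as random tables.
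We get a cheap $m_0$-majority-unique function and add it to the list.
Every covered set now has more than $m_0$ keys.
Since $n_0$ is large, $\Lambda/m_0=O(2^{3\Delta/64})$ is at most $2^{\Delta/16}$, and $m_0\ge\sqrt k\ge128\,\ell$.
So the list is selective.
\end{proof}

\begin{theorem}\label{thm:near}
For admissible parameters with $\Delta\le\kappa/2$, and $b=O(\ell)$, one can build a family of functions from $\bit\ell$ to $\bit b$ with these guarantees:
\begin{itemize}
\item[--] It occupies $k2^{O(n)}\ell$ bits.
\item[--] Its members are evaluated in time $O(\Delta/n)$.
\item[--] It is $k$-independent with probability $1-2^{-\Omega(\kappa+n)}$.
\end{itemize}
\end{theorem}
\begin{proof}
If $\Delta<2n$, use a fully random table.
Otherwise apply Lemma~\ref{lem:step}, with the list from Lemma~\ref{lem:near} and the adapted families from Lemma~\ref{lem:tab}.
Build $\cF'$ recursively, with parameters $(\ell',\kappa-1,n)$ and output length $c_0\ell'$.
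The new excess is $\lfloor\Delta/2\rfloor+1$.
It is at least $n$, at most $2\Delta/3$, and at most $(\kappa-1)/2$, so the hypotheses are preserved.

At depth $i$ the excess is at most $(2/3)^i\Delta$ and the independence is $k2^{-i}$.
This level takes time $O((2/3)^i\Delta/n)$ and space $k2^{-i}2^{O(n)}\ell$, with constants that do not depend on $i$.
Both series are geometric.

The depth is at most $\Delta\le\kappa/2$, so the key lengths are distinct integers no smaller than $\kappa/2$.
The failure probabilities therefore sum to $O(2^{-\kappa/2})$.
This is $2^{-\Omega(\kappa+n)}$, as $\kappa\ge2n\ge2n_0$.
\end{proof}

\subsection{Arbitrary universes}

Put $\nu=320\max(\kappa,n)$.
We first simulate random tables with $\nu$-bit indices.

\begin{lemma}\label{lem:middle}
Let $\kappa\ge2$, $n\ge n_0$ and $b=O(\nu)$.
With failure probability $2^{-\Omega(\kappa+n)}$ we can build a $k$-independent family $\cT$ from $\bit\nu$ to $\bit b$, with evaluation time $O(\nu/n)$ and space $k2^{O(n)}\nu$ bits.
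\end{lemma}
\begin{proof}
If $\kappa\le4n$, a fully random table has $2^{O(n)}$ entries.
Otherwise apply Lemma~\ref{lem:short} with $\sigma=\lfloor\kappa/4\rfloor$ and $c=1600$.
The functions it calls have excess $2\sigma\le\kappa/2$, so Theorem~\ref{thm:near} provides them.
Let $\Gamma$ be the resulting $k$-majority-unique function.
The family consists of the functions $x\mapsto\bigoplus_jT_j(\Gamma(x)_j)$, where the $O(1)$ functions $T_j$ are again sampled independently using Theorem~\ref{thm:near}.
It is adapted to $\Gamma$, and hence $k$-independent.
\end{proof}

With characters this long, a linear code is a filter.

\begin{lemma}\label{lem:code}
Let $\ell>\nu$, $D=\lceil4\ell/\nu\rceil$ and $d=D/\gamma^2$.
With probability at least $1-2^{-\ell}$, a random linear map $E:\bit\ell\to\bit\nu^d$ forms a selective list on its own.
\end{lemma}
\begin{proof}
The probability that some nonzero key is mapped to a string with at least $D$ zero characters is at most $2^{\ell+d-\nu D}\le2^{\ell-\nu D/2}\le2^{-\ell}$.
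Assume that this does not happen.
Then two distinct keys share fewer than $D=\gamma^2d$ cells, so a key is determined by any $D$ of its cells.

If $|B|\le k$, every key in $\cl(B)$ has at least $D$ cells in $E(B)$.
Using $D\le5\ell/\nu$, $\gamma^{-2}\le n$ and $\Delta\ge\ell/2$, we get
\[
|\cl(B)|\le2^dk^D\le2^{D(n+\kappa)}\le2^{\ell/32}\le2^{\Delta/16}.
\]
So $E$ is a $2^{\Delta/16}$-filter, and we may take $m_0=2^{15}$.
\end{proof}

\begin{theorem}\label{thm:general}
The conclusion of Theorem~\ref{thm:near} holds for all admissible parameters.
\end{theorem}
\begin{proof}
We may assume $\Delta>\kappa/2$.
Then $\nu=O(\Delta)$ and $\ell=O(\Delta)$.
Build the family $\cT$ of Lemma~\ref{lem:middle} once, with output length a large enough constant times $\nu$, and condition on its success.
If $\ell\le\nu$, we use $\cT$ itself.

If $\ell>\nu$, take the map $E$ from Lemma~\ref{lem:code}.
It is linear with $d\nu=O(\ell)$ output bits, so it is cheap.
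Obtain families adapted to $E$ from Lemma~\ref{lem:tab}.
Here $d=\Theta(\ell/\nu)$ and $b_0=O(\nu)$, so the functions $T_j$ can be independent samples from $\cT$.
Together they take time $O(d\nu/n)=O(\tau)$ and space $dk2^{O(n)}\nu=k2^{O(n)}\ell$.
The adapted families are thus cheap.

Now apply Lemma~\ref{lem:step}.
Build $\cF'$ recursively with the admissible parameters $(\ell',\kappa,n)$, using the same $\cT$, and stop when the key length is at most $\nu$.
A level with key length $\ell_i$ takes time $O(\ell_i/n)$ and space $k2^{O(n)}\ell_i$, and $\ell_{i+1}\le2\ell_i/3$.
The totals are $O(\ell/n)=O(\Delta/n)$ and $k2^{O(n)}\ell$.
The key lengths are distinct and at least $\nu/2$, so the levels add $O(2^{-\nu/2})$ to the failure probability.
\end{proof}

It remains to choose $n$.
In the next three statements, $u$ and $k$ need not be powers of two, and $[u]=\{0,\dots,u-1\}$.

\begin{theorem}\label{thm:main}
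Let $1\le t\le k\le u$ be integers with $u\ge2$, let $r=u^{O(1)}$ be a power of two, and put $s=k(u/k)^{1/t}$.
On a word RAM with $w=\Omega(\log u)$, a randomized algorithm builds a family $\cF$ of functions from $[u]$ to $[r]$ with these guarantees:
\begin{itemize}
\item[--] The family and one of its members are stored in $O(s\log u)$ bits.
\item[--] A member is evaluated in worst-case time $O(t)$.
\item[--] The family is $k$-independent with probability at least $1-1/s$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $C\ge4$ be an integer constant such that the space in Theorem~\ref{thm:general} is at most $2^{\kappa+Cn}\ell$. Put
\[
\ell=\lceil\log u\rceil,\qquad\kappa=\lceil\log(Ck)\rceil,\qquad
n=\max\Bigl\{n_0,\Bigl\lceil\frac{\log(u/k)}{Ct}\Bigr\rceil\Bigr\}.
\]
Then $2^{\kappa+Cn}=\Theta(s)$ and $\Delta=\ell-\kappa\le\log(u/k)$.
If $\Delta<n$, a fully random table fits in the space.
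Otherwise $\tau\le Ct\le2^\kappa$, so the parameters are admissible.
Theorem~\ref{thm:general} gives the stated time and space, with failure probability $s^{-\Omega(1)}$.

Finally, build a constant number of such families independently, and let $\cF$ consist of the exclusive-ors of one function from each.
This family is $k$-independent as soon as one of the families is.
\end{proof}

\begin{corollary}\label{cor:expander}
Fix $\varepsilon\in(0,1)$, and let $t,k,u,s$ be as in Theorem~\ref{thm:main}.
A randomized algorithm builds a function $\Gamma:[u]\to[M]^d$, with $d=O(t)$ and $M=O(s)$, with these guarantees:
\begin{itemize}
\item[--] It is stored in $O(s\log u)$ bits.
\item[--] All $d$ neighbors of a vertex are computed in time $O(t)$.
\item[--] With probability at least $1-2/s$, every set $S$ of at most $k$ vertices has $|\Gamma(S)|\ge(1-\varepsilon)d|S|$.
\end{itemize}
\end{corollary}
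\begin{proof}
Choose the parameters as in the previous proof, with $C$ large enough to cover the table in Lemma~\ref{lem:walk} as well.
If $\Delta<n$, take $d=1$ and the identity map.
Otherwise apply Lemma~\ref{lem:walk} to a function from the family built in that proof.
The failure probability is at most $1/s+2^{-\ell}\le2/s$.
\end{proof}

\begin{corollary}\label{cor:range}
For an arbitrary range size $r=u^{O(1)}$, the statement of Theorem~\ref{thm:main} holds with space $O(ts\log u)$ bits and failure probability $2/s$.
Here sampling a function requires uniform elements of $[r]$.
\end{corollary}
\begin{proof}
Take $\Gamma$ from Corollary~\ref{cor:expander} with $\varepsilon=1/5$, and let $f(x)=\sum_jT_j(\Gamma(x)_j)\bmod r$ for fully random tables $T_j:[M]\to[r]$.
By \eqref{eq:loss}, every nonempty set of at most $k$ keys has a key with a cell of its own, so $f$ is $k$-independent.
\end{proof}

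\begin{remark}
If $s\ge kt^2$, then $t(u/k)^{1/(2t)}\le(u/k)^{1/t}$.
Doubling $t$ and $k$ in Corollary~\ref{cor:range} then brings the space back to $O(s\log u)$ bits, with failure probability $O(s^{-1/2})$.
\end{remark}

\begin{remark}
Combining $j$ independently built families reduces the failure probability in Theorem~\ref{thm:main} to $s^{-j}$, at a factor $j$ in time and space.
Since $s\ge u^{1/t}$, the choice $j=t$ gives the failure probability $1/u$ of~\cite[Corollary 1]{cpt}, in time $O(t^2)$ and $O(ts)$ words.
\end{remark}

\section{Conclusion}

Up to constant factors, the space-time tradeoff for $k$-independent hashing is the same on the word RAM as in the cell probe model, all the way down to linear space.
This answers the first question in the conclusion of~\cite{cpt}.
Their second question, on efficient expanders stored in space $o(k)$, is not addressed here.
It would also be interesting to make the failure probability superpolynomially small in $s$ at no cost in time, as Applebaum and Kachlon~\cite{applebaum} do for expanders that are written out in full, or to remove it altogether.

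\begin{thebibliography}{99}
\small

\bibitem{aks} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
Deterministic simulation in LOGSPACE. In \emph{Proc.\ STOC}, 1987.

\bibitem{applebaum} B.~Applebaum and E.~Kachlon.
Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error. In \emph{Proc.\ FOCS}, 2019.

\bibitem{chor} B.~Chor, O.~Goldreich, J.~H{\aa}stad, J.~Friedman, S.~Rudich, and R.~Smolensky.
The bit extraction problem or $t$-resilient functions. In \emph{Proc.\ FOCS}, 1985.

\bibitem{cpt} T.~Christiani, R.~Pagh, and M.~Thorup.
From independence to expansion and back again. In \emph{Proc.\ STOC}, 2015.
Numbering follows the full version, arXiv:1506.03676.

\bibitem{dodis} Y.~Dodis, S.~Lovett, and D.~Wichs.
Locally computable high independence hashing. ECCC Report TR26-059, 2026.

\bibitem{guv} V.~Guruswami, C.~Umans, and S.~Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J.\ ACM}, 56(4), 2009.

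\bibitem{hlw} S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications. \emph{Bull.\ Amer.\ Math.\ Soc.}, 43(4):439--561, 2006.

\bibitem{klausen} J.~Klausen, R.~Pagh, and S.~Walzer.
Stuffed IBLTs: Optimal linear multiset sketches. arXiv:2609.17487, 2026.

\bibitem{larsen} K.~G. Larsen, R.~Pagh, G.~Persiano, T.~Pitassi, K.~Yeo, and O.~Zamir.
Optimal non-adaptive cell probe dictionaries and hashing. In \emph{Proc.\ ICALP}, 2024. arXiv:2308.16042.

\bibitem{nz} N.~Nisan and D.~Zuckerman.
Randomness is linear in space. \emph{J.\ Comput.\ Syst.\ Sci.}, 52(1):43--52, 1996.

\bibitem{siegel} A.~Siegel.
On universal classes of extremely random constant-time hash functions. \emph{SIAM J.\ Comput.}, 33(3):505--543, 2004.

\bibitem{spielman} D.~A. Spielman.
Linear-time encodable and decodable error-correcting codes. \emph{IEEE Trans.\ Inf.\ Theory}, 42(6):1723--1731, 1996.

\bibitem{thorup} M.~Thorup.
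Simple tabulation, fast expanders, double tabulation, and high independence. In \emph{Proc.\ FOCS}, 2013.

\bibitem{wegman} M.~N. Wegman and J.~L. Carter.
New hash functions and their use in authentication and set equality. \emph{J.\ Comput.\ Syst.\ Sci.}, 22(3):265--279, 1981.

\end{thebibliography}
\end{document}
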